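\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\title{Explicit Sum-of-Squares Lower Bounds\\ with Almost Polynomially Small Error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
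\maketitle

\begin{abstract}
Hopkins and Lin constructed explicit XOR instances of value $1-\Omega(1)$ that $\Omega(n)$ levels of Sum-of-Squares (SoS) cannot refute. We lower the value to $\frac12+\eps$, keep perfect completeness, and allow $\eps$ to shrink rapidly with $n$. For every fixed $k\ge4$ we construct, in deterministic polynomial time, $k$-XOR instances of value at most $\frac12+\eps$ whose SoS value is $1$ at level
\[
n\cdot 2^{-O\left((\log 1/\eps)^{1+2/(2k-7)}\right)}.
\]
The exponent of $\log(1/\eps)$ tends to $1$ as $k$ grows, and no instances have exponent below $1$. In particular, for every $\alpha<1$ there are explicit instances of constant arity and value at most $\frac12+2^{-(\log n)^\alpha}$ that fool $n^{1-o(1)}$ levels.

The main step is an explicit family of linear projection games of value $\eps$ that fool $\eps^{O(1)}n$ levels, for all $\eps\ge n^{-\Omega(1)}$. We obtain these by placing a quantum Tanner code on the group of a Kaufman--Oppenheim complex of fixed dimension.
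\end{abstract}

\section{Introduction}
A random $k$-XOR instance with $n$ variables and $O(n/\eps^2)$ constraints has value at most $\frac12+\eps$, yet $\eps^{O(1/k)}n$ levels of the Sum-of-Squares (SoS) hierarchy regard it as satisfiable \cite{Gri,Sch,KMOW}. This remains true when $\eps$ is polynomially small in $n$. Much less is known for explicit instances. Following Dinur, Filmus, Harsha and Tulsiani \cite{DFHT}, Hopkins and Lin \cite{HL} constructed $3$-XOR instances that fool $\Omega(n)$ levels and have value $1-\mu$ for a small constant $\mu$. They asked for value $\frac12+\eps$ with perfect completeness. We construct such instances, with a dependence on $\eps$ that approaches the polynomial dependence of random ones.

\begin{theorem}[Main Result]\label{thm:main}
For every $k\ge3$ there is a constant $C_k$ with the following property. For $0<\eps\le\frac14$ let
\[
Q_k(\eps)=2^{C_k(\log 1/\eps)^{1+2/(2k-7)}}\quad(k\ge4),\qquad Q_3(\eps)=2^{\eps^{-C_3}}.
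\]
Given $\eps$ and $n\ge Q_k(\eps)$, a deterministic algorithm running in time $n^{O_k(1)}$ outputs a $k$-XOR instance with at most $n$ variables and at most $n$ constraints such that:
\begin{enumerate}
\item Every assignment satisfies at most a $\frac12+\eps$ fraction of the constraints.
\item The instance is not refuted by $n/Q_k(\eps)$ levels of SoS.
\end{enumerate}
\end{theorem}

For constant $\eps$ this gives the gap $1$ versus $\frac12+\eps$ at $\Omega(n)$ levels, so it contains the main theorem of \cite{HL}. Our focus is on small $\eps$.

\begin{corollary}\label{cor:main}
Let $k\ge4$ and $0<\alpha<1-\frac{2}{2k-5}$. There are explicit $k$-XOR instances of value at most $\frac12+2^{-(\log n)^\alpha}$ that are not refuted by $n^{1-o(1)}$ levels of SoS.
\end{corollary}

Thus arity $4$ allows every $\alpha<1/3$, arity $5$ allows every $\alpha<3/5$, and constant arity allows every $\alpha<1$. A loss of $2^{\Omega_k(\log1/\eps)}$ in the number of levels is necessary even for non-explicit instances (Observation~\ref{obs:upper}). Hence the exponent in Theorem~\ref{thm:main} is within $2/(2k-7)$ of optimal, and Corollary~\ref{cor:main} is false for $\alpha=1$.

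\subsection{Hard Projection Games}
Theorem~\ref{thm:main} is derived from a result on two-variable constraints over large alphabets. There the loss is polynomial, and $\eps$ can be as small as $n^{-\Omega(1)}$.

\begin{theorem}[Hard Projection Games (informal Theorem~\ref{thm:game})]\label{thm:intro-game}
There is a constant $C$ such that for all $\eps\le\frac14$ and $n\ge\eps^{-C}$ one can construct, in time $\poly(n)$, an $\F_2$-linear projection game with at most $n$ label bits in total such that:
\begin{enumerate}
\item Every labeling passes at most an $\eps$ fraction of the tests.
\item The linear system formed by all the tests is not refuted by $\eps^Cn$ levels of SoS.
\end{enumerate}
\end{theorem}

\section{Proof Overview}
The proof has two parts. We turn hard projection games into XOR instances (Section~\ref{sec:xor}), and we construct the games (Section~\ref{sec:construction}). Completeness is simple throughout. Every variable we introduce stands for an affine function of $\poly(1/\eps)$ variables of one base system, so lower bounds on refutation width are inherited.

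\subsection{From Games to XOR}
The labels in Theorem~\ref{thm:intro-game} have $\poly(1/\eps)$ bits. Encoding them by the Hadamard code gives $3$-XOR at exponential cost. For $k\ge4$ we first shorten the labels. We write each long label as a bivariate polynomial, and then lower its degree by $k-3$ rounds of algebraic composition. A round with parameter $w$ adds one query, multiplies the size by $\eps^{-O(w)}$, and replaces the degree $d$ by $O(wd^{1/w})$. Balancing these costs gives the exponent in Theorem~\ref{thm:main}.

\subsection{Constructing the Games}
Let $G=\SL_{12}(\F_p[z]/(z^s))$ with $p=\poly(1/\eps)$. The base system is a Hopkins--Lin instance on a left-right Cayley complex of $G$. Its gap is a constant independent of $p$. In the game, two provers receive overlapping neighborhoods in $G$ and must return consistent local solutions. Suppose they succeed with probability $\eps$. Three steps lead to a global near-solution, which cannot exist.

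First, we attach a short list of popular local solutions to certain faces of the coset complex of $G$. Local solutions are determined only approximately, so they must be clustered, and neighboring faces must obtain matching clusters. Looking for a multiplicative gap among their distances would cost a factor exponential in $1/\eps$. We instead grow the clusters in small additive steps, and stop at a time when almost no face sees a change.

Second, the matchings between lists form an approximate cover of the complex with fewer than $p$ sheets. Every such cover is close to a trivial one. A single sheet gives local solutions that are consistent under right multiplication.

Third, the base equations also involve left multiplication. We therefore index the provers' questions by double cosets. Left translation by an element of order $p$ then preserves agreement with one of the provers. Far fewer than $p$ essentially different global objects can agree with a prover, so the translation must nearly fix our sheet.

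\section{Discussion}
\subsection{Related Work}
\paragraph{Explicit SoS Lower Bounds:}
The instances of \cite{DFHT} fool $\Omega(\sqrt{\log n})$ levels, and those of \cite{HL} fool $\Omega(n)$ levels. Golowich and Kaufman \cite{GK} obtained a strongly explicit version of the latter result. All of these have value $1-\Omega(1)$. As noted in \cite{DFHT,HL}, reductions within SoS \cite{Tul} give the gap $1-\eps$ versus $\frac12+\eps$. Those reductions use parallel repetition, so an $n$-variable output inherits only $n^{O(1/\log(1/\eps))}$ levels. Summing equations along expander walks avoids this loss, but raises the arity to $\Theta(\log1/\eps)$. Our base system uses the quantum Tanner codes of Leverrier and Z\'emor \cite{LZ}, which build on \cite{PK}. Its analysis follows \cite{HL,LZ,DHLV}.

\paragraph{Agreement Tests:}
The link between low-acceptance agreement tests, lists and covers is due to Gotlib and Kaufman \cite{GoK}, Dikstein and Dinur \cite{DDcov}, and Bafna and Minzer \cite{BM}. It led to bounded-degree testers \cite{BLM,DDL,OS,DOV} and to short PCPs \cite{BMVY}. Those testers use complexes whose dimension grows as the error shrinks. We follow the same outline in fixed dimension, with a clustering step inspired by the stability of persistence diagrams \cite{CEH}. The coboundary expansion we need is due to Kaufman, Oppenheim and Weinberger \cite{KOcob,KOW}. Since the dependence on $p$ matters here, Appendix~\ref{app} proves the exact form we use.

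\paragraph{PCP Composition:}
Section~\ref{sec:xor} is a linear version of known PCP constructions. It uses divisibility checks as in \cite{BS}, the degree reduction of \cite{AS,RS,DFKRS}, and Fourier analysis as in \cite{Has}. The error in Corollary~\ref{cor:main} has the same form as that of the constant-query PCPs of Dinur, Fischer, Kindler, Raz and Safra \cite{DFKRS}.

\subsection{Further Directions}
\paragraph{Polynomial Loss:}
The ideal statement is Theorem~\ref{thm:main} with $Q_k(\eps)=\poly(1/\eps)$ for a fixed $k$. We do not prove this. All of our super-polynomial loss comes from shortening labels, which is also the difficulty in the sliding scale conjecture \cite{BGLR}. Can a single explicit instance avoid it?

\paragraph{Arity Three:}
For $k=3$ we reach only $\eps=(\log n)^{-\Omega(1)}$ at $n^{1-o(1)}$ levels. Is a quasi-polynomial loss possible there too?

\section{Preliminaries I: Games to Hardness}
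Logarithms are to base $2$. A $k$-XOR instance is a multiset of equations over $\F_2$, each in exactly $k$ distinct variables. Its value is the largest fraction of equations that one assignment satisfies.

\subsection{Sum-of-Squares and Width}
The level-$t$ SoS relaxation has a unit vector $v_S$ for each set $S$ of at most $t$ variables, and $\langle v_S,v_{S'}\rangle$ must depend only on $S\triangle S'$. It maximizes the average of $\frac12(1+(-1)^b\langle v_S,v_\emptyset\rangle)$ over the equations $\sum_{i\in S}x_i=b$. A system of arity at most $k$ is \emph{not refuted by $t$ levels} if this maximum is $1$ at some level that is at least $\max(t,k)$.

A \emph{refutation} derives $0=1$ by adding two equations at a time. Its \emph{width} is the largest number of variables in one of its lines.

\begin{theorem}[\cite{Gri,Sch}]\label{thm:width}
Let $t\ge k$ be integers. If every refutation of a system of arity at most $k$ has width greater than $4t$, then its level-$t$ relaxation has value $1$.
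\end{theorem}

\begin{observation}\label{obs:upper}
If an $n$-variable $k$-XOR instance has value at most $\frac12+\eps$ and level-$t$ value $1$, where $k\le t\le n$, then $t\le k(2\eps)^{1/k}n$.
\end{observation}
\begin{proof}
On any $t$ variables the relaxation defines a distribution that satisfies all equations inside them. Choose $t$ variables at random, satisfy those equations, and set the other variables uniformly. The expected value is $\frac12+\frac12\binom tk/\binom nk\ge\frac12+\frac12(t/(kn))^k$.
\end{proof}

\subsection{Linear Games}
A \emph{game with $j$ leaves} has vertices of two kinds, centers and leaves, each labeled by a vector over $\F_2$. It also has a multiset of tests. A test consists of a center, $j$ distinct leaves, and affine equations on their labels, under which the center label determines the leaf labels. The value $\val(\cG)$ is the largest fraction of tests that one labeling passes.

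In a \emph{projection game}, $j=1$ and each center $v$ has a system $M_vx_v=b_v$. A test $\tau$ on $(v,u)$ checks this system and checks $x_u=\pi_\tau x_v$ for a linear map $\pi_\tau$.

\begin{definition}[Local Image]
A game is an \emph{$\ell$-local image} of a linear system $\cI$ if:
\begin{enumerate}
\item Each vertex has an \emph{honest label}, which is an affine function of at most $\ell$ variables of $\cI$.
\item For each test there are at most $\ell$ equations of $\cI$ such that the honest labels pass whenever these equations hold.
\end{enumerate}
We use the same term for linear systems, treating variables as vertices and equations as tests.
\end{definition}

\begin{lemma}\label{lem:local}
Suppose $\cI$ has arity at most $a$ and all its refutations have width at least $w>a\ell$. Then all refutations of an $\ell$-local image of $\cI$ have width at least $w/\ell$.
\end{lemma}
\begin{proof}
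Any $\ell$ equations of $\cI$ involve fewer than $w$ variables, so they are consistent. Every equation they imply is therefore a sum of some of them, and can be derived in width $a\ell$. Substituting honest labels into a refutation of width $w'$ thus gives a refutation of $\cI$ of width at most $\max(a\ell,\ell w')$.
\end{proof}

\subsection{List Decoding}
We use the following \emph{packing bound}. If events of probability at least $\delta$ have pairwise intersections of probability at most $\delta^2/5$, then there are at most $2/\delta$ of them. Indeed, by inclusion--exclusion, the union of $\lceil2/\delta\rceil$ such events would have probability greater than $1$.

\begin{theorem}[Line-Point Test \cite{HKSS}]\label{thm:ldt}
There is a constant $C$ such that the following holds for $0<\delta\le\frac12$, $D\ge1$ and $q\ge(D/\delta)^C$. Let $f:\F_q^m\to\F_q$, and assign to each line a polynomial of degree at most $D$. Suppose that $f$ agrees with the polynomial of a random line at a random point of that line with probability at least $\delta$. Then $f$ agrees with some polynomial of total degree at most $D$ on at least a $\delta/2$ fraction of $\F_q^m$.
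\end{theorem}

\section{From Games to Hardness}\label{sec:xor}
This section derives Theorem~\ref{thm:main} from the following result, which is proved in Section~\ref{sec:construction}.

\begin{theorem}\label{thm:game}
There is a constant $C$ such that the following holds for $0<\eps\le\frac14$, $T=\lceil\eps^{-C}\rceil$ and $N\ge T$. In time $\poly(N)$ one can construct a linear system $\cI$ of arity $O(1)$ and a projection game $\cG$ with at most $N$ tests such that:
\begin{enumerate}
\item $\val(\cG)\le\eps$.
\item Labels have at most $T$ bits. Each center has at most $T$ equations and lies in at most $T$ tests.
\item $\cG$ is a $T$-local image of $\cI$, and all refutations of $\cI$ have width at least $N/T$.
\end{enumerate}
\end{theorem}
Theorem~\ref{thm:intro-game} follows by taking $N=\lfloor n/(2T)\rfloor$ and applying Lemma~\ref{lem:local} and Theorem~\ref{thm:width}.

Let $q$ be a power of $2$. In a \emph{polynomial game with $m$ points}, leaves are labeled by elements of $\F_q$ and centers by bivariate polynomials over $\F_q$. A test evaluates the center's polynomial at $m$ specified points and checks $\F_q$-affine equations on these values. It also requires each of its leaves to equal a specified one of the values. We write $\val_D$ for the value when center labels have total degree at most $D$. The \emph{honest degree} is a bound on the total degree of the honest labels.

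\begin{lemma}[Arithmetization]\label{lem:arith}
Let $\cG$ be as in Theorem~\ref{thm:game}, let $\delta\le\frac12$, and let $q\ge(DT/\delta)^C$ for a large constant $C$. There is a polynomial game $\cG'$ with one leaf, $11$ points and at most $Nq^2$ tests. It is a $T$-local image of $\cI$ with honest degree $O(T^2/\delta^2)$, and
\[
\val_D(\cG')\le2\delta+(2/\delta)\val(\cG).
\]
\end{lemma}
\begin{proof}
\textbf{Construction:} Pad all labels and all systems $M_vx=b_v$ to length $T$. Fix a generator $\omega$ of $\F_q^*$ and a set $\Xi\subset\F_q$ of size $\lceil5T/\delta^2\rceil$. For $y\in\F_q^T$ write $y(\xi)=\sum_{i<T}y_i\xi^i$. A test $\tau$ on $(v,u)$ and an element $\xi\in\Xi$ define two affine forms in the label $x$ of $v$:
\[
\Lambda(x)=(\pi_\tau x)(\xi),\qquad\Lambda'(x)=(M_vx-b_v)(\xi).
\]
Let $Y$ be the polynomial of degree less than $T$ with $Y(\omega^i)=x_i$, and let $Z(X)=\prod_{i<T}(X-\omega^i)$. For each such form $c+\sum_{i<T}c_ix_i$, interpolate $A(\omega^i)=c_i$ for $i<T$, and $S(\omega^i)=c+\sum_{l<i}c_lx_l$ for $i\le T$. There is then a polynomial $V$ of degree at most $T$ with
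\begin{equation}\label{eq:sum}
S(1)=c,\qquad S(\omega X)-S(X)=A(X)Y(X)+Z(X)V(X).
\end{equation}
The honest label $P_v$ interpolates $Y$, and all the polynomials $S,V$ belonging to $v$, as its restrictions to fixed distinct values of the first variable. Its degree is $O(T|\Xi|)$. The leaves are the pairs $(u,\xi)$, with honest label $x_u(\xi)$.

A new test is a triple $(\tau,\xi,\chi)$ with $\chi\in\F_q$. It checks \eqref{eq:sum} at $X=\chi$ for both forms. It also checks that $S(\omega^T)$ equals the label of $(u,\xi)$ for $\Lambda$, and equals $0$ for $\Lambda'$. This reads $11$ values of $P_v$. Each new honest label is affine in a single old label, and the new test passes whenever $\tau$ does.

\textbf{Soundness:} Given labels of degree at most $D$, read off $Y$ and set $x_v=(Y(\omega^i))_{i<T}\in\F_q^T$. If one of the identities \eqref{eq:sum} is false, the test passes with probability at most $(D+T)/q\le\delta$ over $\chi$. Otherwise each $S(\omega^T)$ is the true value of its form at $x_v$.

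For each $u$, list the vectors $y\in\F_q^T$ for which $y(\xi)$ is the label of $(u,\xi)$ for at least a $\delta$ fraction of $\Xi$. By the packing bound there are at most $2/\delta$. Let $\rho$ be the fraction of $\tau$ for which $M_vx_v=b_v$ and $\pi_\tau x_v$ is in the list of $u$. For any other $\tau$, the true values pass for at most a $\delta$ fraction of $\xi$. So the labeling has value at most $2\delta+\rho$.

Now choose a random list element at each $u$, and apply to every coordinate an $\F_2$-linear map $\F_q\to\F_2$ that fixes $1$. This gives a labeling of $\cG$ of expected value at least $\rho\delta/2$.
\end{proof}

\begin{lemma}[Degree Reduction]\label{lem:reduce}
Let $\cG$ be a polynomial game with $j$ leaves, $m$ points and $N$ tests that is a $T$-local image of $\cI$ with honest degree $d$. Let $w\ge1$ be an integer, $h=\lceil(d+1)^{1/w}\rceil$, $\delta\le\frac12$, and $q\ge(mD/\delta)^C$ for a large constant $C$. There is a polynomial game $\cG'$ with $j+1$ leaves, $m+1$ points and $Nq^{4w+2}$ tests. It is a $T$-local image of $\cI$ with honest degree $2mwh$, and
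\[
\val_D(\cG')\le2\delta+(8/\delta)\val_{Dh^w}(\cG).
\]
\end{lemma}
\begin{proof}
\textbf{Construction:} Let $\iota(X,Y)=(X^{h^i},Y^{h^i})_{0\le i<w}$. Writing exponents in base $h$ turns the honest label $P_v$, linearly, into a polynomial $\tilde P_v$ on $\F_q^{2w}$ of degree at most $2wh$ with $\tilde P_v\circ\iota=P_v$. Keep the old leaves. For each old center $v$ and each $x\in\F_q^{2w}$, add a leaf $(v,x)$ with honest label $\tilde P_v(x)$.

Fix distinct $a_0,\dots,a_m\in\F_q$. A new center is a triple $(\tau,y,y')$, where $y,y'\in\F_q^{2w}$ and $\tau$ is an old test with center $v$ and points $z_1,\dots,z_m$. Let $\Gamma$ be the curve of degree at most $m$ with $\Gamma(a_0)=y$ and $\Gamma(a_i)=\iota(z_i)$, and put $\Lambda(a,b)=\Gamma(a)+by'$. The honest label of the new center is $\tilde P_v\circ\Lambda$.

This center has one test for each $(a,b)\in\F_q^2$. Given a label $P$, the test runs $\tau$ on the values $P(a_i,0)$, and checks that $P(a,b)$ is the label of $(v,\Lambda(a,b))$. Locality is preserved as in Lemma~\ref{lem:arith}.

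\textbf{Soundness:} Fix a labeling of degree at most $D$, and let $f_v(x)$ be the label of $(v,x)$. Let $\mathcal L_v$ consist of the polynomials of degree at most $D$ that agree with $f_v$ on at least a $\delta/4$ fraction of points. The Schwartz--Zippel lemma and the packing bound give $|\mathcal L_v|\le8/\delta$. Let $B_v$ be the set of points at which $f_v$ agrees with no member of $\mathcal L_v$.

No assignment of degree-$D$ polynomials to lines agrees with $f_v$ \emph{at a point of $B_v$} with probability $\delta$ or more. To see this, replace $f_v$ by $x_1^{D+1}$ outside $B_v$ and apply Theorem~\ref{thm:ldt}. The resulting polynomial has agreement at least $\delta/2$, of which at most $(D+1)/q\le\delta/4$ lies outside $B_v$. It therefore belongs to $\mathcal L_v$ and agrees with $f_v$ somewhere in $B_v$, a contradiction.

Conditioned on $a\notin\{a_1,\dots,a_m\}$ and $y'\ne0$, the map $\Lambda(a,\cdot)$ parametrizes a uniform line, and $b$ selects a uniform point on it. So the test passes with $\Lambda(a,b)\in B_v$ with probability at most $\delta+(m+1)/q$. If it passes in any other way, then $P(a,b)=g(\Lambda(a,b))$ for some $g\in\mathcal L_v$. Except with probability $8mD/(\delta q)$, this forces $P=g\circ\Lambda$. In that case $g\circ\iota$, which has degree at most $Dh^w$, passes $\tau$ together with the old leaves. Labeling each $v$ by $g\circ\iota$ for a random $g\in\mathcal L_v$ proves the bound.
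\end{proof}

\begin{lemma}[Hadamard Encoding]\label{lem:had}
Let $\cG$ be a game with $j$ leaves and $N$ tests that is a $T$-local image of $\cI$. Suppose its labels have at most $b$ bits and its tests have at most $b$ equations. There is a $(j+2)$-XOR instance with at most $(j+2)N4^b$ variables and constraints that is a $T$-local image of $\cI$ and has value at most $\frac12+\frac12\sqrt{\val(\cG)}$.
\end{lemma}
\begin{proof}
Pad all center labels to $b$ bits and all tests to $b$ equations. For each vertex $v$ that occurs in a test and each linear form $\alpha$ on its label, create a variable $z_{v,\alpha}$ with honest value $\alpha(x_v)$. For centers create a second copy $z'_{v,\alpha}$. To generate a constraint, choose a test, a form $\alpha$ on its center, and a subset of its equations. If these equations sum to $\alpha_0(x_v)+\sum_i\alpha_i(x_{u_i})=c$, the constraint is
\[
z_{v,\alpha}+z'_{v,\alpha+\alpha_0}+\sum_{i=1}^jz_{u_i,\alpha_i}=c.
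\]
The honest values satisfy it whenever the test passes.

View an assignment as $\pm1$-valued functions $f_v,f'_v,f_u$ of the forms. Fourier expansion shows that the fraction of satisfied constraints minus the fraction of violated ones is
\[
\E_\tau\sum_{(x_0,\dots,x_j)\text{ passing }\tau}\hat f'_v(x_0)\hat f_v(x_0)\prod_i\hat f_{u_i}(x_i).
\]
Each $x_0$ occurs in at most one passing tuple. By Cauchy--Schwarz and Parseval, the square of this quantity is at most $\E_\tau\sum\hat f_v(x_0)^2\prod_i\hat f_{u_i}(x_i)^2$. This is the expected value of a labeling drawn from the squared Fourier coefficients, so it is at most $\val(\cG)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Implicit constants here may depend on $k$. First let $k\ge4$, and put
\[
R=\log(1/\eps),\qquad r=k-3,\qquad u=R^{1/(2r-1)}.
\]
Set $\eps_r=\eps^2$ and $\eps_{i-1}=\eps_i^2/64$, so that $\eps_{-1}=2^{-O(R)}$. Take the game of Theorem~\ref{thm:game} with value at most $\eps_{-1}$. It has $T=2^{O(R)}$. Apply Lemma~\ref{lem:arith} with $\delta=\eps_0/4$ to obtain $\cG_0$. For $i=1,\dots,r$, obtain $\cG_i$ from $\cG_{i-1}$ by Lemma~\ref{lem:reduce} with $\delta=\eps_i/4$ and
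\[
w_i=\lceil u^2\rceil\quad(i<r),\qquad w_r=\lceil u\rceil.
\]
The honest degrees satisfy $\log d_0=O(u^{2r-1})$ and $\log d_i\le\log(d_{i-1}+1)/w_i+O(\log2w_i)$. Hence $\log d_i=O(u^{2r-1-2i})$ for $i<r$. In the last round $h_r=O(1)$, so $d_r=O(u)$.

Put $D_r=d_r$ and $D_{i-1}=D_ih_i^{w_i}$. Since $h_i^{w_i}\le2^{w_i}(d_{i-1}+1)$ and $w_i\le2R$, every $D_i$ is $2^{O(R)}$. None of these parameters depends on $q$, so a single $q=2^{O(R)}$ meets all the hypotheses. By induction, $\val_{D_i}(\cG_i)\le\eps_i$.

Restrict the center labels of $\cG_r$ to degree $d_r$. The resulting game has $k-2$ leaves, $N2^{O(u^2R)}$ tests, and labels of $O(d_r^2\log q)=O(u^2R)$ bits. Each test has $O(R)$ equations over $\F_2$. Lemma~\ref{lem:had} gives a $k$-XOR instance of value at most $\frac12+\eps$ with at most $NM$ variables and constraints, where
\[
\log M=O(u^2R)=O\bigl(R^{1+2/(2k-7)}\bigr).
\]
For $k=3$, apply Lemma~\ref{lem:had} directly to a projection game of value at most $\eps^2$. This gives $\log M=\eps^{-O(1)}$.

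In both cases take $N=\lfloor n/M\rfloor$. Every step runs in time $\poly(n)$, and the output is a $T$-local image of $\cI$. For $C_k$ large, the assumption $n\ge Q_k(\eps)$ makes $N/T^2$ larger than the arity of $\cI$. Lemma~\ref{lem:local} then gives refutation width at least $N/T^2$, which exceeds $8kn/Q_k(\eps)$. Theorem~\ref{thm:width} completes the proof.
\end{proof}

\section{Preliminaries II: Constructing the Games}\label{sec:prelim2}
From now on all implicit constants are absolute. Let $p$ be a sufficiently large prime, let $s\ge40$, and let $G=\SL_{12}(\F_p[z]/(z^s))$.

\subsection{Coset Complexes}
Write $E_{ij}(f)$ for an elementary matrix, with indices in $\Z_{12}$. For $i\in\Z_{12}$ and $I\subseteq\Z_{12}$ put
\[
U_i=\{E_{i,i+1}(a+bz):a,b\in\F_p\},\quad H_I=\langle U_i:i\in I\rangle,\quad K_i=H_{\Z_{12}\setminus\{i\}},\quad W=\bigcup_iU_i.
\]
The groups $U_i$ generate $G$, and $U_i$ commutes with $U_j$ unless $j=i\pm1$. If $I$ is a proper subset, then $H_I$ is unitriangular after a cyclic shift of indices. Its $(i,j)$ entry is an arbitrary polynomial of degree at most $j-i$ when $i,\dots,j-1\in I$, and is zero otherwise. Each monomial entry comes from one iterated commutator. So $|H_I|=p^{O(1)}$, and every element of $H_I$ is a word of length $O(1)$ in the $U_i$, $i\in I$.

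The \emph{coset complex} has a top face $\{gK_i:i\in\Z_{12}\}$ for each $g\in G$. Let $P_I$ denote averaging over right multiplication by $H_I$, acting on $L^2(G)$.

\begin{theorem}[\cite{KO,DD19}]\label{thm:KO}
We have $H_I\cap H_J=H_{I\cap J}$, and the coset complex is a one-sided $O(p^{-1/2})$-local spectral expander. There is $\lambda=O(p^{-1/2})$ such that $\|P_IP_J-P_{I\cup J}\|\le\lambda$ for all $I,J\subseteq\Z_{12}$.
\end{theorem}
The first sentence is from \cite{KO}. The second is the bound of \cite{DD19} on colored walks, applied to the types $I\setminus J$ and $J\setminus I$ in the links of faces of type $\Z_{12}\setminus(I\cup J)$.

\subsection{Views and Sampling}
For $0\le j\le6$ let $S_j=H_{\Z_{12}\setminus\{j,-j\}}$, and call a coset $gS_j$ a \emph{view of level $j$}. Views of level $0$ are \emph{points}. For a uniform $g\in G$, write $\sigma_j=gS_j$.

\begin{lemma}[Sampling]\label{lem:sample}
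The sequence $\sigma_0,\dots,\sigma_6$ is a Markov chain. Moreover:
\begin{enumerate}
\item[(a)] Let $j$ lie strictly between $i$ and $l$. Fix $\sigma_l$ and a $[0,1]$-valued function $\phi$ of $\sigma_i$. Then $|\E[\phi\mid\sigma_j]-\E[\phi\mid\sigma_l]|\ge\eta$ with conditional probability at most $\lambda^2/\eta^2$.
\item[(b)] If $B\subseteq G$ is invariant under right multiplication by $U_j$ and $U_{-j}$, then $\E(\Pr[B\mid\sigma_j]-\Pr[B])^2\le\lambda^2$.
\item[(c)] If $\phi(\sigma_2)=\phi'(\sigma_3)$ with probability $1-\zeta$, then $\phi$ takes a single value with probability $1-O(\zeta)$. The same holds conditioned on any value of $\sigma_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Represent $\Z_{12}$ by $-5,\dots,6$. For $0<j<6$ we have $S_j=H_{\{|i|<j\}}\times H_{\{|i|>j\}}$. Within a coset of $S_j$, views of lower level depend only on the first factor, and views of higher level only on the second. This is the Markov property.

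For (a), apply Theorem~\ref{thm:KO} on the coset $\sigma_l$, with $I$ and $J$ the complements of $\{\pm j,\pm l\}$ and $\{\pm i,\pm l\}$, and use Chebyshev's inequality. For (b), take $J=\{\pm j\}$ and let $I$ be its complement. For (c), replace the values of $\phi$ and $\phi'$ by orthonormal vectors. Theorem~\ref{thm:KO} gives $2\zeta\ge(1-\lambda)\operatorname{Var}\phi\ge(1-\lambda)(1-\max_a\Pr[\phi=a])$, with or without the conditioning.
\end{proof}

\subsection{Gluing}
A function $\phi$ on $H_I$ is \emph{$\zeta$-invariant under $J\subseteq I$} if $\Pr_{g\in H_I,\,x\in U_i}[\phi(gx)\ne\phi(g)]\le\zeta$ for all $i\in J$. By the triangle inequality, the probability is then at most $2\zeta$ for each fixed $x\in U_i$. If $J\ne\Z_{12}$, it is $O(\zeta)$ for each fixed $x\in H_J$. In that case, taking the plurality value on each coset of $H_J$ changes $\phi$ on an $O(\zeta)$ fraction of inputs. We call this \emph{rounding} $\phi$.

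\begin{lemma}[Gluing]\label{lem:glue}
Let $L<p$ and $I\subseteq\Z_{12}$. Let $\{J_a\}$ be a family of at most $12$ subsets of $I$ such that any three elements of $I$, not necessarily distinct, lie in a common $J_a$. Let $\psi_a:H_I\to\Sym(L)$, and suppose each pointwise product $\psi_a^{-1}\psi_b$ is $\zeta$-invariant under $J_a\cap J_b$. Then there is $\psi:H_I\to\Sym(L)$ such that each $\psi_a^{-1}\psi$ is $O(\zeta)$-invariant under $J_a$.
\end{lemma}
The proof is in Appendix~\ref{app}. The implicit constant does not depend on $p$, $s$ or $L$.

\subsection{Local Codes and Expanding Generators}\label{sec:codes}
For codes $C_1,C_2\subseteq\F_2^\Delta$ let $C_1\boxplus C_2=C_1\otimes\F_2^\Delta+\F_2^\Delta\otimes C_2=(C_1^\perp\otimes C_2^\perp)^\perp$. The pair is \emph{$\kappa$-product-expanding} if each $c\in C_1\boxplus C_2$ is a sum of at most $|c|/(\kappa\Delta)$ matrices, each consisting of a single column from $C_1$ or a single row from $C_2$.

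\begin{theorem}[\cite{KP,DHLV}]\label{thm:KP}
There is $\kappa>0$ such that, for every sufficiently large $\Delta$ divisible by $4$, there are codes $C_1,C_2$ of dimensions $\Delta/4$ and $3\Delta/4$ for which both $(C_1,C_2)$ and $(C_1^\perp,C_2^\perp)$ are $\kappa$-product-expanding.
\end{theorem}

The group $\mathrm{EL}_{12}(\Z[z])$ has property (T) \cite{EJ}. It is generated by the $48$ matrices $E_{i,i+1}(\pm1)$, $E_{i,i+1}(\pm z)$, and $G$ is a quotient of it. The lazy walk on $G$ with these generators therefore has a spectral gap independent of $p$ and $s$. Let $A$ be the multiset of all $\Delta=96^r$ words of length $r$ in these generators and $48$ copies of the identity. Fix an absolute constant $r$ so large that Theorem~\ref{thm:KP} applies, and so that the left and right Cayley graphs of $A$ have normalized second singular value at most $\kappa/8$. Note that $A\subseteq W^r$.

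\section{Constructing the Games}\label{sec:construction}
We build the base system, prove an agreement theorem for views, and then combine the two.

\subsection{The Base System}
The following is the construction of \cite{HL}, carried out on $G$. Our Cayley graphs need not be Ramanujan, so we include a proof.

\begin{lemma}\label{lem:base}
In time $\poly(|G|)$ one can construct a linear system $\cI$ with a block $x(g)$ of $O(1)$ variables for each $g\in G$, and one equation in $x(g)$ and $x(agb)$ for each $(g,a,b)\in G\times A\times A$, such that:
\begin{enumerate}
\item Every assignment violates $\Omega(|G|)$ equations.
\item Every refutation has width $\Omega(|G|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Regard $(g,a,b)$ as a square with vertices $(g,00)$, $(ag,10)$, $(gb,01)$ and $(agb,11)$. Call the classes $00,11$ even and the other two odd. The squares at a vertex form an $A\times A$ grid. Each of the $2\Delta$ edges at that vertex corresponds to a row or column of the grid, and to the same row or column at its other endpoint.

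Let $B$ be spanned by the words of $C_1\otimes C_2$ placed on even grids, and $B'$ by the words of $C_1^\perp\otimes C_2^\perp$ placed on odd grids. An even and an odd grid meet in whole rows or in whole columns, so $B\perp B'$. Each space has dimension at most $\frac38\Delta^2|G|$. Linear algebra therefore finds some $\beta\in B'^\perp\setminus B$. The block $x(g)$ holds the coordinates of two words $x_0(g),x_1(g)\in C_1\otimes C_2$, and the equations are
\[
x_0(g)_{ab}+x_1(agb)_{ab}=\beta(g,a,b).
\]

\begin{claim}\label{cl:ss}
Let $c=\kappa/(64\Delta)$, and let $e$ be a vector on the squares with $|e|\le c|G|$. Let $Z$ be the set of odd vertices on whose grid $e$ is not in $C_1\boxplus C_2$. Then $\dist(e,B)=O(|Z|)$. The same holds for $B'$, the even vertices and the dual codes.
\end{claim}

We first finish the proof assuming the claim. The set of violated equations is a vector in $\beta+B$. It has $Z=\emptyset$ and is not in $B$, so its weight exceeds $c|G|$.

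Each line of a refutation is the sum of the equations in some set $e$ of squares. It involves a variable of an even vertex exactly when $e$ is not in $C_1^\perp\boxplus C_2^\perp$ on that grid. Adding an element of $B'$ to $e$ does not change the line. So whenever $\dist(e,B')\le c|G|$, the line has $\Omega(\dist(e,B'))$ variables. The last line has no variables and has $e\notin B'$, so its distance exceeds $c|G|$. Distance is subadditive and is at most $1$ for the initial equations. Some line therefore has distance between $c|G|/2$ and $c|G|$, and this line has $\Omega(|G|)$ variables.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:ss}]
The two cases are symmetric. Call a square \emph{bad} if it touches $Z$. At each odd vertex outside $Z$, write the restriction of $e$ as a sum of columns from $C_1$ and rows from $C_2$, and place these words on the corresponding edges. Use zero words at vertices of $Z$ and at vertices where $e$ vanishes. Call an edge \emph{active} if its word is nonzero. At most $4\Delta|e|$ edges are active. On every square that is not bad, the two edges at either odd vertex sum to $e$.

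A \emph{move} at a vertex adds the rows and the columns of some $y\in C_1\otimes C_2$ to the edges there. If the vertex is even, it also adds $y$ to $e$. With the bad squares held fixed, moves preserve both the property just stated and the coset $e+B$. Apply moves as long as they reduce the number of active edges.

Let $d(v)$ count the active edges at $v$, and let $b(v)$ count the bad squares at $v$. Two decompositions of the same matrix differ by a move. So by product expansion, the sum of the edge words at $v$ has weight at least $\kappa\Delta d(v)$. On a square that is not bad, the four edges sum to zero. If the two edges at $v$ sum to $1$ there, then one of the other two is active. Hence
\[
\kappa\Delta\,d(v)\le\sum_{v'\sim v}d(v')+b(v).
\]
Multiply by $d(v)$ and sum over $v$. The support of $d$ has size at most $8\Delta|e|\le\kappa|G|/8$. Expander mixing therefore bounds the first term on the right by $2\Delta(\kappa/8+\kappa/8)\sum_vd(v)^2$. The second term is at most $8\Delta^3|Z|$. Thus only $O(|Z|)$ edges are active. The final $e$ is supported on bad squares and on squares of active edges, so it has weight $O(|Z|)$.
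\end{proof}

\subsection{Agreement with Polynomial Loss}
A \emph{table} is a function on points, with values in an arbitrary set. For a view $\sigma$ of level $j$ and tables $\alpha,\beta$, define the pseudometric
\[
d_\sigma(\alpha,\beta)=\Pr[\alpha(\sigma_0)\ne\beta(\sigma_0)\mid\sigma_j=\sigma].
\]

\begin{theorem}\label{thm:agree}
There is a constant $C$ such that the following holds for $\eps,\gamma\in(0,\frac12]$ and $p\ge(\eps\gamma)^{-C}$. Let $F$ assign a table to each view of level $1$ or $6$, and suppose that
\[
\Pr\bigl[d_{\sigma_1}(F(\sigma_1),F(\sigma_6))=0\bigr]\ge\eps.
\]
Then there is a table $y$ with $\Pr[d_{\sigma_j}(F(\sigma_j),y)\le\gamma]=\Omega(\eps^4)$ for both $j=1$ and $j=6$.
\end{theorem}
\begin{proof}
For a small absolute constant $c$, set
\[
L=\lceil8/\eps\rceil,\quad\theta=\frac{\eps}{8L},\quad\zeta=c\gamma\eps^3,\quad M=\lceil L/\zeta\rceil,\quad\eta=\frac{\zeta}{LM}.
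\]
Choose $C$ so that $\lambda\le\eta^{10}$ and $L<p$. Call an event \emph{negligible} if it has probability $O(\zeta)$. Below we apply Lemma~\ref{lem:sample} to $O(L^2)$ functions at a time, with accuracy $\Omega(\eta/L)$. The total failure probability is $O(\eta^{14})$. It remains negligible after a use of Markov's inequality with threshold $\eta/2$.

\paragraph{Popular tables:}
For a view $\sigma$ of level at least $2$, let
\[
\agr_\sigma(\alpha)=\Pr[d_{\sigma_1}(\alpha,F(\sigma_1))=0\mid\sigma].
\]
Call a view $v$ of level $6$ \emph{good} if $\agr_v(F(v))\ge\eps/2$. Good views have probability at least $\eps/2$.

Let $\sigma$ have level $j\in\{2,3,4,5\}$. Choose a maximal set $A_\sigma$ of tables with $\agr_\sigma\ge\eps/4$ and pairwise $d_\sigma$-distances greater than $\eta$. Two of these tables can both agree with $F(\sigma_1)$ only if their $d_{\sigma_1}$-distance is $0$. This has probability at most $\lambda^2/\eta^2$, so the packing bound gives $|A_\sigma|\le L$.

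For good $v$, let $r_\sigma(v)$ be a fixed choice of $\alpha\in A_\sigma$ with $d_\sigma(F(v),\alpha)\le\eta$, if one exists. Give $\alpha\in A_\sigma$ the \emph{mass}
\[
\nu_\sigma(\alpha)=\Pr[r_\sigma(\sigma_6)=\alpha\mid\sigma].
\]
By maximality, $r_\sigma(v)$ is defined whenever $v$ is good and $\agr_\sigma(F(v))\ge\eps/4$. For each good $v$, Lemma~\ref{lem:sample}(a) shows that this fails with probability at most $16\lambda^2/\eps^2$. By Lemma~\ref{lem:sample}(b), outside a negligible event $\sigma_6$ is good with probability at least $\eps/3$ given $\sigma_j$. So outside a negligible event, $A_{\sigma_j}$ has total mass at least $\eps/4$ and contains a table of mass at least $2\theta$.

\paragraph{Comparing two views:}
Let $\sigma=\sigma_i$ and $\tau=\sigma_j$, where $2\le i<j\le5$. Say that $\alpha\in A_\sigma$ and $\beta\in A_\tau$ are \emph{related} if $d_\sigma(\alpha,\beta)\le3\eta$. The \emph{shadow} of a subset of one of these two sets consists of all elements of the other that are related to one of its members. Call $(\sigma,\tau)$ \emph{typical} if:
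\begin{enumerate}
\item $|d_\sigma-d_\tau|\le\eta$ on all pairs from $A_\tau$.
\item Taking a shadow, in either direction, lowers mass by at most $\eta$.
\end{enumerate}
For a typical pair, taking a shadow raises diameter by at most $7\eta$. Here each set is measured in the pseudometric of its own view.

Atypical pairs are negligible. The first condition follows from Lemma~\ref{lem:sample}(a). For the second, the same lemma with $\sigma$ fixed shows that, outside a negligible event,
\begin{equation}\label{eq:mass}
\bigl|\Pr[r_\sigma(\sigma_6)=\alpha\mid\tau]-\nu_\sigma(\alpha)\bigr|\le\frac{\eta}{2L}\qquad\text{for all }\alpha\in A_\sigma.
\end{equation}
Next fix $\tau$ and a good $v$ with $r_\tau(v)$ defined. By the Markov property and sampling, $d_\sigma(F(v),r_\tau(v))\le2\eta$ except with probability $\lambda^2/\eta^2$. When this holds and $r_\sigma(v)$ is defined, $r_\sigma(v)$ and $r_\tau(v)$ are related. So outside a negligible set of pairs $(\sigma,\tau)$, the following event has conditional probability at most $\eta/2$: the view $\sigma_6$ is good, but $r_\sigma(\sigma_6)$ and $r_\tau(\sigma_6)$ are not both defined and related. Together with \eqref{eq:mass}, this gives the second condition in both directions.

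\paragraph{Stable clusters:}
For $1\le t\le M+2$, call $S\subseteq A_\sigma$ \emph{$t$-heavy} if it has diameter at most $10t\eta$ and mass at least $2\theta-t\eta$. Since $(M+2)\eta\le\theta$, heavy sets are nonempty. Join two $t$-heavy sets if their union has diameter at most $20t\eta$. A \emph{$t$-cluster} is the union of the sets in one connected component.

Heavy sets that intersect are joined, so distinct components give disjoint clusters. Any two tables in a cluster are connected by at most $L$ steps of length at most $20t\eta$. Clusters therefore have diameter $O(\zeta)$.

Every $t$-cluster lies inside a $(t+1)$-cluster. Consider twice the number of clustered tables minus the number of clusters. This quantity lies in $[0,2L]$ and increases whenever the family of clusters changes. So there are at most $2L$ changes. Call $\sigma$ \emph{quiet} if its clusters are the same at times $t$, $t+1$ and $t+2$. By averaging, we can fix $t\le M$ so that at each of the four levels a view fails to be quiet with probability $O(L/M)=O(\zeta)$.

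\begin{claim}\label{cl:bij}
A typical pair of quiet views $(\sigma_i,\sigma_j)$ determines a bijection $c_{ij}$ from the clusters of $\sigma_j$ to those of $\sigma_i$, and corresponding clusters contain related tables. Outside a negligible event, $c_{2i}c_{ij}=c_{2j}$ for all $2<i<j\le5$.
\end{claim}
\begin{proof}
For $t'\in\{t,t+1\}$, the shadow of a $t'$-heavy set is $(t'+1)$-heavy, and joined sets have joined shadows. So the shadows of all $(t+1)$-heavy subsets of one cluster lie in a single cluster. This defines a map on clusters in each direction. If $S$ is $t$-heavy, then the shadow of its shadow meets $S$. The two maps are therefore inverse to each other.

For the last assertion, we may assume by sampling that $|d_{\sigma_2}-d_{\sigma_i}|\le\eta$ on $A_{\sigma_i}\cup A_{\sigma_j}$. Take a $t$-heavy $S\subseteq A_{\sigma_j}$. Consider its direct shadow in $A_{\sigma_2}$ and its shadow by way of $A_{\sigma_i}$. Both are $(t+2)$-heavy, and all their elements are within $d_{\sigma_2}$-distance $7\eta$ of $S$. Their union has diameter at most $(10t+15)\eta$, so they are joined at time $t+2$.
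\end{proof}

\paragraph{From clusters to a table:}
By Claim~\ref{cl:bij} and Lemma~\ref{lem:sample}(c), there is a number $L_0\le L$ such that all four views have $L_0$ clusters outside a negligible event. A table of mass $2\theta$ is a heavy set by itself, so $L_0\ge1$. Number the clusters of each view. Regard $c_{ij}$ as a function of $(\sigma_i,\sigma_j)$ with values in $\Sym(L_0)$, using the identity where it is undefined.

Apply Lemma~\ref{lem:glue} with $I=\Z_{12}$, $J_j=\Z_{12}\setminus\{\pm j\}$ and $\psi_j=c_{2j}$ for $2\le j\le5$, where $c_{22}=1$. Any three indices lie in one of these four sets. Also, $\psi_i^{-1}\psi_j$ is $O(\zeta)$-close to $c_{ij}$, which is invariant under $J_i\cap J_j$. Rounding $\psi_j^{-1}\psi$ gives functions $\phi_j(\sigma_j)$ with $c_{23}=\phi_2\phi_3^{-1}$ outside a negligible event. After renumbering the clusters by $\phi_2$ and $\phi_3$, the map $c_{23}$ is the identity outside a negligible event.

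For $a\in[L_0]$ choose a table $y^a_\sigma$ from the $a$th cluster of $\sigma$, or arbitrarily if there is none. Then $d_{\sigma_2}(y^a_{\sigma_2},y^a_{\sigma_3})=O(\zeta)$ outside a negligible event. By the Markov property,
\[
\Pr[y^a_{\sigma_2}(\sigma_0)\ne y^a_{\sigma_3}(\sigma_0)]=O(\zeta).
\]
Applying Lemma~\ref{lem:sample}(c) at each point gives a table $y^a$ with $\E\,d_{\sigma_2}(y^a_{\sigma_2},y^a)=O(\zeta)$.

With probability at least $\theta$, the table $r_{\sigma_2}(\sigma_6)$ is defined and lies in one of the $L_0$ clusters. So for some $a$, with probability at least $\theta/L=\Omega(\eps^3)$, the view $\sigma_6$ is good and $d_{\sigma_2}(F(\sigma_6),y^a_{\sigma_2})=O(\zeta)$. Put $y=y^a$. For small $c$, Markov's inequality gives $\Pr[d_{\sigma_2}(y^a_{\sigma_2},y)>\gamma/8]\le\theta/(4L)$. By Lemma~\ref{lem:sample}(a), it follows that with probability at least $\theta/(2L)$ the view $\sigma_6$ is good and $d_{\sigma_6}(F(\sigma_6),y)\le\gamma/2$.

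Given such a view, $F(\sigma_1)$ agrees with $F(\sigma_6)$ with probability at least $\eps/2$. One more use of sampling gives $d_{\sigma_1}(F(\sigma_1),y)\le\gamma$ with conditional probability at least $\eps/4$.
\end{proof}

\subsection{The Double Coset Game}
\begin{proof}[Proof of Theorem~\ref{thm:game}]
Let $\rho=\Theta(\eps^4)$ be the lower bound in Theorem~\ref{thm:agree}, and let $\gamma=c\rho^2$ for a small constant $c$. Choose a prime $p=\eps^{-O(1)}$ large enough for that theorem, with $\lambda\le\gamma\rho/2$ and $p\ge4/\rho^2$. Take the largest $s$ with $|G|\le N$. Increasing $s$ by one multiplies $|G|$ by $p^{143}$, so $|G|\ge N/p^{143}$. By taking the constant in $T$ large, we may assume that $|G|$ exceeds any given constant power of $p$. Let $\cI$ be the system of Lemma~\ref{lem:base}.

\paragraph{Construction:}
There is one test for each $g\in G$. Its center and leaf are the double cosets
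\[
v=U_0\,g\,S_6,\qquad u=K_0\,g\,S_1.
\]
Define the neighborhood $D(g)=W^{r+1}gK_0W^r$, which depends only on the point $gK_0$. Let $D_u=\bigcup_{g\in u}D(g)$, and let $D_v$ be the union of the sets $D_u$ over all tests at $v$.

The label of a vertex assigns the blocks of $\cI$ indexed by its set $D_u$ or $D_v$. The equations of a center $v$ are the equations $(g,a,b)$ of $\cI$ with $g,agb\in D_v$. A test checks these equations, and checks that the leaf label is the restriction of the center label.

\paragraph{Completeness:}
All the sets above have size $p^{O(1)}$, and the honest labels are restrictions of an assignment to $\cI$. Items 2 and 3 of the theorem follow from Lemma~\ref{lem:base}. The width bound also shows that the equations of each center are consistent.

\paragraph{Soundness:}
Suppose a labeling has value greater than $\eps$. We may assume that every center label satisfies its equations. Extend all labels by zero to $G$. For $j\in\{1,6\}$, let $F(gS_j)$ be the following table. It takes the label of $K_0gS_1$ if $j=1$, or of $U_0gS_6$ if $j=6$, and sends a point $hK_0$ to the restriction of that label to $D(h)$.

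If test $g$ passes, then $d_{\sigma_1}(F(\sigma_1),F(\sigma_6))=0$. Theorem~\ref{thm:agree} thus gives a table $y$ for which both sets
\[
\mathcal E_j=\{g:d_{gS_j}(F(gS_j),y)\le\gamma\},\qquad j\in\{1,6\},
\]
have density at least $\rho$. Write $y_g=y(gK_0)$. We may take this to be an assignment on $D(g)$.

Lemma~\ref{lem:sample}(b) has the following consequence.
\begin{quote}
$(*)$ Let $B\subseteq G$ be right-invariant under $U_j$ and $U_{-j}$. If $\Pr[B\mid\sigma_j]\le2\gamma$ with probability at least $\rho^2/2$, then $\Pr[B]\le3\gamma$.
\end{quote}

\begin{claim}\label{cl:consistent}
For uniform $g$, each of the following fails with probability $O(\gamma/\rho^2)$.
\begin{enumerate}
\item The assignment $y_g$ satisfies all the equations $(g,a,b)$ with $a,b\in A$.
\item For a fixed $b\in W$, the assignments $y_g$ and $y_{gb}$ agree on their common domain.
\item For a fixed $a\in U_i$, the assignments $y_g$ and $y_{ag}$ agree on $D_i(g)=W^rU_igK_0W^r$.
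\end{enumerate}
\end{claim}
\begin{proof}
The first event depends only on $gK_0$. On each coset of $S_6$ inside $\mathcal E_6$, it fails with probability at most $\gamma$. Apply $(*)$.

The second is trivial unless $b\in U_0$. In that case the event is right-invariant under $U_6$, which commutes with $b$ and lies in $K_0$. On a coset of $S_6$ inside $\mathcal E_6$, both $g$ and $gb$ are uniform. So except with probability $2\gamma$, the assignments $y_g$ and $y_{gb}$ are restrictions of the same label. Apply $(*)$ again.

For the third, take $j=6$ if $i=0$, and $j=1$ otherwise. By our choice of double cosets, $F(agS_j)=F(gS_j)$ for all $g$. For $m\in\Z_p$, let $\delta(m)$ be the probability that $y_g$ and $y_{a^mg}$ differ on $D_i(g)$. This event depends only on $gK_0$. Since $D_i(ag)=D_i(g)$, we have $\delta(m+m')\le\delta(m)+\delta(m')$.

Cauchy--Schwarz over the orbits of $\langle a\rangle$ gives $\E_m\Pr[\mathcal E_j\cap a^{-m}\mathcal E_j]\ge\rho^2$. So for at least $\rho^2p/2$ values of $m$, this intersection has density at least $\rho^2/2$. On each coset of $S_j$ inside it, $y_g$ and $y_{a^mg}$ are restrictions of the same label except with probability $2\gamma$. By $(*)$, these values of $m$ have $\delta(m)\le3\gamma$. By the Cauchy--Davenport theorem, $1\in\Z_p$ is a sum of $\lceil4/\rho^2\rceil$ such values. Hence $\delta(1)=O(\gamma/\rho^2)$.
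\end{proof}

Define a global assignment by $x(g)=y_g(g)$. Fix $a=a_r\cdots a_1$ and $b=b_1\cdots b_r$ in $A$, with all letters in $W$, and consider the walk
\[
g,\ gb_1,\ \dots,\ gb,\ a_1gb,\ \dots,\ agb.
\]
Each element $h$ of this walk is uniform in $G$, and $agb\in W^rhW^r$. By Claim~\ref{cl:consistent}, the value $y_h(agb)$ is constant along the walk except with probability $O(\gamma/\rho^2)$. When it is constant, $y_g(agb)=x(agb)$. By the first part of the claim, $x$ therefore violates only an $O(\gamma/\rho^2)=O(c)$ fraction of $\cI$. For small $c$ this contradicts Lemma~\ref{lem:base}.
\end{proof}

\appendix
\section{Proof of the Gluing Lemma}\label{app}
We follow the strategy of \cite{KOcob,KOW}. Short derivations of relations handle the links, and the Steinberg relations rule out small covers.

A \emph{$1$-cochain} assigns group elements $c_{uv}=c_{vu}^{-1}$ to oriented edges. Its \emph{defect} is the probability that $c_{uv}c_{vw}\ne c_{uw}$ on a random triangle of a random top face. It is a \emph{cocycle} if its defect is $0$, and a \emph{coboundary} if it has the form $c_{uv}=\phi_u\phi_v^{-1}$. The distance between two cochains is the probability that they differ on a random edge of a random top face. We use two published results.

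\begin{theorem}[\cite{DDcos}, as stated in \cite{KOW}]\label{thm:DD}
Consider a one-sided $\lambda$-local spectral expander of dimension at least $3$, with any coefficient group. Suppose that in every vertex link, each $1$-cochain of defect $\zeta$ is within $\zeta/\beta$ of a coboundary. If $\beta'=(1-\lambda)\beta/24-e\lambda$ is positive, then each $1$-cochain of defect $\zeta$ on the whole complex is within $\zeta/\beta'$ of a cocycle.
\end{theorem}

\begin{theorem}[\cite{DS}]\label{thm:K2}
The group $G$ is presented by its elementary matrices and the Steinberg relations. These are $E_{ij}(f)E_{ij}(f')=E_{ij}(f+f')$, then $[E_{ih}(f),E_{hj}(f')]=E_{ij}(ff')$ for distinct $i,h,j$, and $[E_{ij}(f),E_{kl}(f')]=1$ for $j\ne k$ and $l\ne i$.
\end{theorem}

\subsection{Relations}
Define $U_i\le\SL_{12}(\K[z])$ as before, over an arbitrary field $\K$. A \emph{basic relation} is a word with product $1$ whose letters come from at most three of the $U_i$. Let $\hat H_I$ be the free product of the $U_i$, $i\in I$, modulo the basic relations among them. We write $[a,b]=aba^{-1}b^{-1}$, and all congruences are modulo $12$.

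An \emph{arc} is a pair of integers $i<j$ with $i\not\equiv j$ such that $i,\dots,j-1$ lie in $I$ modulo $12$. Arcs are taken up to shifts by $12$. A \emph{cut} of the arc is an integer $h$ with $i<h<j$ and $h\not\equiv i,j$. Define subgroups of $\hat H_I$ by $Y_{i,i+1}=U_i$ and, for longer arcs, $Y_{ij}=\langle[Y_{ih},Y_{hj}]:h\text{ a cut}\rangle$.

\begin{lemma}\label{lem:arcs}
\leavevmode
\begin{enumerate}
\item[(a)] $Y_{ij}=[Y_{ih},Y_{hj}]$ for each cut $h$.
\item[(b)] $Y_{ij}$ and $Y_{kl}$ commute if $j\not\equiv k$ and $l\not\equiv i$.
\item[(c)] If $I\ne\Z_{12}$, the natural map $\hat H_I\to\SL_{12}(\K[z])$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (a) and (b) together, by induction on the largest length of an arc involved.

For (a), let $h<h'$ be incongruent cuts. Take $a\in Y_{ih}$, $b\in Y_{hh'}$ and $c\in Y_{h'j}$, and put $u=[a,b]$ and $v=[b,c]$. By induction, $a$ commutes with $c$ and $u$ commutes with $v$. Hence $ava^{-1}=[ub,c]=v[u,c]$, that is,
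\begin{equation}\label{eq:assoc}
[u,c]=[v^{-1},a].
\end{equation}
By induction, the elements $u$ generate $Y_{ih'}$, and this group centralizes $[Y_{ih},Y_{hj}]$. The identity $[u_1u_2,c]=u_1[u_2,c]u_1^{-1}[u_1,c]$ then gives $[Y_{ih'},Y_{h'j}]\subseteq[Y_{ih},Y_{hj}]$. The reverse inclusion is symmetric. Two congruent cuts can be compared through a third cut lying between them.

For (b), use a second induction on the sum of the two lengths. If one arc has a cut congruent to neither endpoint of the other, split it there using (a). Otherwise both lengths are at most $3$. If one of them is $3$, the other arc is its middle step. If both are $2$, the arcs share a step. In every case at most three of the groups $U_i$ are involved, so the commutation is a basic relation.

For (c), part (b) shows that $Y_{ij}$ is abelian and that the commutator map $Y_{ih}\times Y_{hj}\to Y_{ij}$ is bi-additive. Equation \eqref{eq:assoc} becomes $[[a,b],c]=[a,[b,c]]$. So $Y_{ij}$ is generated by iterated commutators of elements of $U_i,\dots,U_{j-1}$, and these are multi-additive and independent of the bracketing. By the basic relations, the commutator of two adjacent factors depends only on the product of their entries. We may therefore move scalars between factors and permute the entries.

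It follows that $Y_{ij}$ is a quotient of the $(j-i)$th symmetric power of $\K\oplus\K z$. Multiplication maps this power isomorphically onto the polynomials of degree at most $j-i$, so $Y_{ij}$ embeds in the matrix group. Finally, any two of the groups $Y_{ij}$ either commute or have their commutators in the group of the concatenated arc. Thus each element of $\hat H_I$ is a product of one element from each $Y_{ij}$, in order of length. Such a product is the identity matrix only if every factor is trivial.
\end{proof}

\begin{corollary}\label{cor:area}
For every $\ell$ there is $\ell'$, independent of $p$ and $s$, with the following property. Let $I\ne\Z_{12}$. Every word of length at most $\ell$ in the $U_i$, $i\in I$, that is trivial in $G$ equals, in the free product, a product of at most $\ell'$ conjugates of basic relations of length at most $\ell'$.
\end{corollary}
\begin{proof}
Entries of $H_I$ have degree less than $s$, so such a word is already trivial over $\F_p[z]$. Suppose there were a counterexample for every $\ell'$. Their ultraproduct is a trivial word over a field $\K$. By Lemma~\ref{lem:arcs}(c), it is a finite product of conjugates of basic relations. This identity in the free product is certified by finitely many polynomial equations among the coefficients of the letters. By \L o\'s's theorem, an identity of the same shape holds for infinitely many of the counterexamples, which is a contradiction.
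\end{proof}

\subsection{Covers}
\begin{lemma}\label{lem:covers}
If $L<p$, every $\Sym(L)$-valued cocycle on the coset complex is a coboundary.
\end{lemma}
\begin{proof}
Write $c_{ij}(g)$ for the value on the edge $(gK_i,gK_j)$. Let $\Omega$ be the set of pairs $(g,(a_i)_{i\in\Z_{12}})$ with $a_i\in[L]$ and $a_i=c_{ij}(g)a_j$ for all $i\ne j$. There are $L$ such pairs over each $g$. An element $x\in K_i$ acts on $\Omega$ by sending $g$ to $gx$ and keeping $a_i$. These actions agree on $K_i\cap K_j$.

Let $\hat G$ be the permutation group they generate. It is a quotient of $\hat H_{\Z_{12}}$ over $\F_p$, and it maps onto $G$. The kernel of the latter map embeds in $\Sym(L)^G$, so it has no element of order $p$.

For distinct $i,j\in\Z_{12}$, let $Z_{ij}\le\hat G$ be generated by the groups of all arcs with endpoints congruent to $i$ and $j$. By Lemma~\ref{lem:arcs}(b), $Z_{ij}$ is abelian. It has exponent $p$, by induction on length and bi-additivity of commutators. It therefore maps isomorphically onto the group of all $E_{ij}(f)$ in $G$. We also have $[Z_{ih},Z_{hj}]\subseteq Z_{ij}$, and $Z_{ij}$ commutes with $Z_{kl}$ when $j\ne k$ and $l\ne i$. So the lifts of the elementary matrices satisfy the Steinberg relations. They generate $\hat G$, and Theorem~\ref{thm:K2} gives $\hat G\cong G$.

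Thus $\Omega$ consists of $L$ regular orbits. Let $\phi_i(g)$ send $l\in[L]$ to the coordinate $a_i$ of the element over $g$ in the $l$th orbit. Then $\phi_i$ depends only on $gK_i$, and $c_{ij}=\phi_i\phi_j^{-1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
First let $I\ne\Z_{12}$. For each $i\in I$ fix an index $a$ with $i\in J_a$, and put $\omega_x(g)=\psi_a(g)\psi_a(gx)^{-1}$ for $x\in U_i$. By hypothesis, any other such index gives the same value except with probability $2\zeta$ over $g$. Extend $\omega$ to the free product by the rule $\omega_{ww'}(g)=\omega_w(g)\omega_{w'}(gw)$.

A basic relation $w$ has all its letters within one $J_a$, so the product defining $\omega_w$ telescopes. Hence $\omega_w(g)=1$ except with probability $2|w|\zeta$. The same bound holds for conjugates of $w$. By Corollary~\ref{cor:area}, every trivial word $w$ of bounded length has $\omega_w(g)=1$ except with probability $O(\zeta)$.

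Choose a word $w_h$ of bounded length for each $h\in H_I$. For a random $g_0\in H_I$, define $\psi(g_0h)=\omega_{w_h}(g_0)^{-1}$. Apply the previous bound to the words $w_hxw_{hx}^{-1}$ and average. This gives a $g_0$ such that, for each $i\in I$, we have $\omega_x(g)=\psi(g)\psi(gx)^{-1}$ except with probability $O(\zeta)$ over $g$ and $x\in U_i$. Rearranging gives the conclusion.

This case also shows that vertex links satisfy the hypothesis of Theorem~\ref{thm:DD} with $\beta=\Omega(1)$. A link is the coset complex of some $H_I$ with $|I|=11$. Given a cochain of defect $\zeta$ on it, view its values on edges of type $(a,b)$ as a function $c_{ab}$ on $H_I$, with $c_{aa}=1$. Apply the lemma with $J_a=I\setminus\{a\}$ and $\psi_a=c_{a_0a}$ for a fixed $a_0$. Rounding $\psi_a^{-1}\psi$ gives functions $\phi_a$ on vertices such that $c_{ab}$ is within $O(\zeta)$ of $\phi_a\phi_b^{-1}$.

Now let $I=\Z_{12}$. Apply the first case on each coset of $K_i$, using the sum of the invariance errors on that coset in place of $\zeta$. Averaging over cosets gives $\chi_i:G\to\Sym(L)$ such that each $\psi_a^{-1}\chi_i$ is $O(\zeta)$-invariant under $J_a\setminus\{i\}$. Then $\chi_i^{-1}\chi_j$ is $O(\zeta)$-invariant under $\Z_{12}\setminus\{i,j\}$. Rounding these functions, once for each unordered pair $\{i,j\}$, gives a cochain of defect $O(\zeta)$ on the coset complex.

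By Theorem~\ref{thm:DD} and Lemma~\ref{lem:covers}, this cochain is within $O(\zeta)$ of a coboundary $\phi_i\phi_j^{-1}$. So every function $\chi_i\phi_i$ is within $O(\zeta)$ of $\psi:=\chi_0\phi_0$. Given $l\in J_a$, choose $i\ne l$. Then $\psi_a^{-1}\psi$ is within $O(\zeta)$ of $(\psi_a^{-1}\chi_i)\phi_i$, which is $O(\zeta)$-invariant under $\{l\}$.
\end{proof}
\end{document}
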